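\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Hilb}{{\rm Hilb}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\exc}{{\rm exc}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title[Donaldson-Thomas invariants of singular $3$-folds]
{Donaldson-Thomas invariants of singular $3$-folds under blowups and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the blowup formula of Hu and Li from the blowup of a smooth point to
resolutions of projective $3$-folds with canonical singularities, and we show that
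it fails for log terminal singularities. The formula defines Donaldson-Thomas
invariants of every projective terminal $3$-fold. We then prove the flop formula for
all flops of $\Q$-factorial terminal projective $3$-folds.
\end{abstract}

\maketitle

\section{\bf Introduction}

The Donaldson-Thomas invariants of a smooth projective $3$-fold are integrals over
the virtual classes of its Hilbert schemes of curves \cite{Thomas, MNOP1, MNOP2}.
Their behaviour under birational maps was first studied by Hu and Li \cite{H-L},
following work of Li and Ruan \cite{L-R} in Gromov-Witten theory. For the blowup
$p\colon\tilde X\to X$ of a point, Hu and Li showed that the reduced partition
functions with primary insertions agree in the classes $\beta$ and $p^!\beta$. They
also compared the partition functions on the two sides of a flop of
$(-1,-1)$-curves.

Ke \cite{Ke1} added descendents to the blowup formula and proved it for the blowup
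of a smooth curve $C$ with $K_X\cdot C<0$. His paper is written for stable pairs and
discusses the Donaldson-Thomas versions. The flop formula was proved for smooth
Calabi-Yau $3$-folds by Toda \cite{Toda} and Calabrese \cite{Calabrese}, and for
certain Calabi-Yau orbifolds by Jiang \cite{Jiang}. Ke \cite{Ke2} proved it for
disjoint $(-2)$-curves on any smooth $3$-fold and conjectured it for all smooth
flops. These results do not cover the varieties of the minimal model program, which
have terminal or canonical singularities and are in general neither smooth nor
orbifolds. Gromov-Witten invariants of terminal Fano $3$-folds have been defined
through $\Q$-smoothings when these exist, see \cite{H-S}. We work with resolutions
instead, so no assumption on deformations or on the sign of $K_X$ is needed.

Our main result, Theorem \ref{blowupthm}, concerns a projective $3$-fold $X$ with
canonical singularities. Take a resolution $f\colon Y\to X$ which is crepant outside
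finitely many points. Then for insertions $\tau$ made of classes of positive degree
on $X$, the series
\[
\frac{\sum_{K_{Y/X}\cdot\alpha=0}Z'_{DT}(Y;q\mid f^*\tau)_\alpha\, v^\alpha}
     {\sum_{f_*\alpha=0}Z'_{DT}(Y;q)_\alpha\, v^\alpha}
\]
does not depend on $Y$. The theorem also treats resolutions which are not crepant
over some curves of $X$. For terminal $X$ the denominator can be dispensed with, and
we obtain Donaldson-Thomas invariants of $X$ itself. For smooth $X$ we obtain
\[
Z'_{DT}(X;q\mid\tau)_\beta=Z'_{DT}(Y;q\mid f^*\tau)_{f^!\beta}
\]
for every birational morphism $f$ whose fundamental locus consists of points and of
curves $C$, possibly singular, with $K_X\cdot C<0$ (Corollary \ref{terminal}). This
does not follow by iterating the known formulae, because a factorization of $f$ may
blow up curves of positive canonical degree. Example \ref{sharp} shows that the
formula is false for such a blowup. It also shows that ``canonical'' cannot be
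weakened to ``log terminal''. Our second result, Theorem \ref{flopthm}, is the flop
formula for all flops of $\Q$-factorial terminal $3$-folds, Gorenstein or not. It
yields a birational invariant of non-uniruled $3$-folds.

The only degeneration formula we use is that of Li and Wu \cite{L-W} for a smooth
divisor. The exceptional locus of $f$ is reducible, and we degenerate along each of
its components separately. This shows that the lowest class in which a certain
identity fails meets every component nonnegatively. Positivity of the discrepancies
then excludes that class. The triangular relation between absolute and relative
invariants on which this rests goes back to Maulik and Pandharipande \cite{M-P}, see
also \cite{HLR, P-P}. We derive the form we need from a theorem of Li, Qin and Wang
\cite{LQW}. Weak factorization is used as in the work of Borisov and Libgober
\cite{B-L} on elliptic genera. The link between discrepancies and virtual dimensions
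appears in symplectic geometry in \cite{McLean}. For flops we use the local
involution of Koll\'ar \cite{Kollar1}, together with a deformation argument for the
singularities where that involution is missing.

Section 2 fixes notation and proves the triangularity lemma. The blowup formula and
the counterexample are in Section 3, and flops are treated in Section 4.

\section{\bf Preliminaries}

We work over $\C$. Cohomology has rational coefficients, and $\K=\Q((q))$. A
resolution is a birational morphism from a smooth projective $3$-fold.

Let $Y$ be a smooth projective $3$-fold and $\alpha\in H_2(Y,\Z)$. The moduli space
$I_n(Y,\alpha)$ of ideal sheaves of subschemes of class $\alpha$ and Euler
characteristic $n$ has a virtual class of dimension $-K_Y\cdot\alpha$. Let
$\mathcal I$ be the universal ideal sheaf. For $k\ge0$ and homogeneous
$\gamma\in H^*(Y)$, the descendent $\tilde\tau_k(\gamma)$ is the operator
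\[
(-1)^{k+1}\pi_{1*}\big(ch_{k+2}(\mathcal I)\cdot\pi_2^*\gamma\cap\pi_1^*(\,\cdot\,)\big)
\]
on the homology of $I_n(Y,\alpha)$. Its {\it degree} is $k-1+\frac12\deg\gamma$, and
it vanishes if this number is negative. An {\it insertion} $\tau$ is a product of
descendents, possibly the empty product $1$, and $\deg\tau$ is the sum of their
degrees. It is a {\it $V$-insertion} if all its classes lie in the graded subspace
$V\subset H^*(Y)$. Maps on cohomology are applied to insertions factor by factor.

We only use reduced partition functions, so we shorten $Z'_{DT}$ to $Z$:
\[
Z(Y\mid\tau)_\alpha=
\frac{\sum_nq^n\int_{[I_n(Y,\alpha)]^{\vir}}\tau}
     {\sum_nq^n\int_{[I_n(Y,0)]^{\vir}}1}\in\K .
\]
These series are constant in smooth projective families. We count $0$ as an
effective class. Then
\begin{gather}
Z(Y\mid\tau)_\alpha\ne0\ \Longrightarrow\
\alpha\text{ is effective and }\deg\tau=-K_Y\cdot\alpha,\label{dim}\\
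Z(Y\mid\tau\,\tilde\tau_0(\gamma))_\alpha=(\gamma\cdot\alpha)\,Z(Y\mid\tau)_\alpha
\qquad\text{for }\gamma\in H^2(Y).\label{divisor}
\end{gather}
The {\it height} of a curve class is its degree on a fixed ample divisor. There are
finitely many effective classes of bounded height. So the series
$\sum c_\alpha v^\alpha$, with $\alpha$ effective and $c_\alpha\in\K$, form a ring
in which every series with constant term $1$ is invertible.

Let $F\subset Y$ be a smooth connected surface. The relative moduli space has a map
$\epsilon\colon I_n(Y/F,\alpha)\to\Hilb(F,F\cdot\alpha)$, see \cite{MNOP2, L-W}. We
collect the relative invariants in the class
\[
R(Y/F\mid\tau)_\alpha=
\frac{\sum_nq^n\,\epsilon_*\big(\tau\,[I_n(Y/F,\alpha)]^{\vir}\big)}
     {\sum_nq^n\int_{[I_n(Y/F,0)]^{\vir}}1}
\in H^*(\Hilb(F,F\cdot\alpha))\otimes\K .
\]
It vanishes unless $\alpha$ is effective. If $F\cdot\alpha<0$, the Hilbert scheme is
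empty and the group on the right is zero.

Now let $\iota\colon S\hookrightarrow Y$ be a smooth connected subvariety of
dimension at most $2$. Let $p\colon\tilde Y\to Y$ be its blowup, with exceptional
divisor $F$. When $S$ is a surface, $\tilde Y=Y$ and $F=S$. Blowing up $S\times0$ in
$Y\times\C$ degenerates $Y$ to $\tilde Y\cup_FP$, where
$\pi\colon P=\PP(N_{S/Y}\oplus\cO)\to S$. Let $s\colon S\to P$ be the zero section.
A class on $Y$ extends to the total space by pullback. A class $\iota_*\delta$ also
extends by pushforward from the strict transform of $S\times\C$, and this extension
restricts to $0$ on $\tilde Y$ and to $s_*\delta$ on $P$.

Let $\sigma$ be an insertion on $Y$, and let $\omega$ be a product of descendents of
classes on $S$. A class in $H_2(P,\Z)$ is determined by its image
$\xi\in H_2(S,\Z)$ and its degree $k$ on $F$. Put
\[
C(\sigma,\omega)_{\xi,k}=q^{-k}\,
R(P/F\mid\pi^*\iota^*\sigma\cdot s_*\omega)_{(\xi,k)} .
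\]
The degeneration formula of Li and Wu \cite[Theorem 1.4]{L-W} reads
\begin{equation}\label{degeneration}
Z(Y\mid\sigma\cdot\iota_*\omega)_\alpha=
\sum_{\sigma=\pm\sigma_1\sigma_2}\ \sum_{p_*\alpha_1+\iota_*\xi=\alpha}
\pm\big\langle R(\tilde Y/F\mid p^*\sigma_1)_{\alpha_1},\,
C(\sigma_2,\omega)_{\xi,F\cdot\alpha_1}\big\rangle .
\end{equation}
The first sum distributes the factors of $\sigma$, with the sign produced by
reordering odd classes. In the second sum $\alpha_1$ and $\xi$ are effective. The
bracket is the Poincar\'e pairing of the Hilbert scheme. Since \cite{L-W} proves the
formula for virtual cycles, it holds for each $\alpha\in H_2(Y,\Z)$ separately.

For the rest of this section $S=D$ is a surface.

\begin{lemma}\label{span}
For each $k\ge0$, the classes $C(1,\omega)_{0,k}$ span $H^*(\Hilb(D,k))\otimes\K$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a relative subscheme of class $(0,k)$ in an expansion of $P$. We
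still write $\pi$ for the projection to $D$, whose fibres are chains of rational
curves. The scheme-theoretic image $T=\pi(\Delta)$ is finite. As $\cO_\Delta$ is a
quotient of $\cO_{\pi^{-1}T}$, we have $H^1(\cO_\Delta)=0$. Also $T$ contains the
intersection of $\Delta$ with the relative divisor, which has length $k$. Hence
\[
\chi(\cO_\Delta)=h^0(\cO_\Delta)\ge{\rm length}(T)\ge k.
\]
Suppose equality holds. Then $\Delta\subset\pi^{-1}T$ have the same cycle, and
$\pi^{-1}T$ has no embedded points, so $\Delta=\pi^{-1}T$. By stability the target
is not expanded. The tangent space at $\Delta$ is
${\rm Hom}(\pi^*I_T,\pi^*\cO_T)={\rm Hom}(I_T,\cO_T)$. Thus for $n=k$ the map
$\epsilon$ is an isomorphism onto $\Hilb(D,k)$, which is smooth of the virtual
dimension $2k$.

On this moduli space $\tilde\tau_j(s_*\delta)$ is multiplication by
$(-1)^j\pi_{1*}(ch_{j+2}(\cO_{\mathcal T})\cdot\pi_2^*\delta)$, where
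$\mathcal T\subset\Hilb(D,k)\times D$ is the universal subscheme. These classes
generate the ring $H^*(\Hilb(D,k))$ for every smooth projective surface $D$
\cite{LQW}. So the $C(1,\omega)_{0,k}$ are power series in $q$ whose constant terms
span $H^*(\Hilb(D,k))$.
\end{proof}

Let $V\subset H^*(Y)$ be a graded subspace containing $\iota_*H^*(D)$. Let
$\mathcal S$ be a set of effective classes which contains $\alpha_1$ whenever it
contains $\alpha_1+\iota_*\xi$ with $\alpha_1$ and $\xi$ effective. Consider a
family $\Theta(\sigma)_\alpha\in\K$ indexed by $V$-insertions $\sigma$ and classes
$\alpha\in\mathcal S$. We say that $\Theta$ {\it expands along $D$}, with
{\it relative part} $\Psi$, if
$\Psi(\sigma)_\alpha\in H^*(\Hilb(D,D\cdot\alpha))\otimes\K$ and
\begin{equation}\label{expand}
\Theta(\sigma\cdot\iota_*\omega)_\alpha=
\sum_{\sigma=\pm\sigma_1\sigma_2}\ \sum_{\alpha_1+\iota_*\xi=\alpha}
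\pm\big\langle\Psi(\sigma_1)_{\alpha_1},\,
C(\sigma_2,\omega)_{\xi,D\cdot\alpha_1}\big\rangle
\end{equation}
for all $\sigma$, $\omega$ and $\alpha\in\mathcal S$. A {\it leading class} of
$\Theta$ is a class of least height among the $\alpha$ with
$\Theta(\sigma)_\alpha\ne0$ for some $\sigma$.

\begin{lemma}\label{leading}
Suppose that $\Theta$ expands along $D$ with relative part $\Psi$.
\begin{enumerate}
\item[(i)] If $\Theta$ vanishes in all heights less than $m\le\infty$, then so does
$\Psi$.
\item[(ii)] Every leading class $\alpha$ of $\Theta$ satisfies $D\cdot\alpha\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\Psi(\sigma)_\alpha\ne0$ with $\alpha$ of least height, and then with as few
factors in $\sigma$ as possible. Formula (\ref{expand}) reduces to
\[
\Theta(\sigma\cdot\iota_*\omega)_\alpha=
\big\langle\Psi(\sigma)_\alpha,\,C(1,\omega)_{0,D\cdot\alpha}\big\rangle,
\]
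which is nonzero for some $\omega$ by Lemma \ref{span}. This proves (i). For a
leading class $\alpha$, part (i) leaves only the terms with $\alpha_1=\alpha$ in
(\ref{expand}). They vanish if $D\cdot\alpha<0$.
\end{proof}

\section{\bf Resolutions of canonical $3$-folds and a blowup formula}

Let $X$ be a projective $3$-fold with canonical singularities, and let $B\subset X$
be a closed subset of dimension at most one. For a resolution $f\colon Y\to X$ write
\[
K_{Y/X}=K_Y-f^*K_X=\sum a_iD_i,\qquad a_i>0,
\]
with distinct prime divisors $D_i$. We say that $f$ is {\it crepant outside $B$} if
$f(D_i)\subset B$ for all $i$. Every resolution is crepant outside some $B$. There
always exist resolutions which are crepant outside a finite set: resolve the isolated
singularities of a crepant terminal model \cite[Theorem 6.23]{K-M}.

For $\alpha\in H_2(Y,\Z)$ put $\kappa(\alpha)=-K_X\cdot f_*\alpha$. We use three
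kinds of classes.
\begin{itemize}
\item $N_Y$ is the group of classes with $D_i\cdot\alpha=0$ for all $i$.
\item $\Gamma_Y$ is the group of classes whose image in $H_2(X,\Q)$ is in the span
of the irreducible curves $C\subset B$ with $K_X\cdot C=0$. If there are no such
curves, the effective classes in $\Gamma_Y$ are those contracted by $f$.
\item $\alpha$ is {\it admissible} if there is no irreducible curve $C\subset B$
with $K_X\cdot C>0$ such that $f_*\alpha-[C]$ is effective.
\end{itemize}

In this section $\tau$ denotes a product of descendents of classes in $H^{>0}(X)$
which restrict to zero on each irreducible curve of $B$. The last condition is
automatic for classes of degree at least $3$, and it is empty when $B$ is finite. We
also write $\tau$ for its pullback to any resolution. Define
\begin{equation}\label{Phi}
\Phi_Y(\tau)=\sum_\alpha\Phi_Y(\tau)_\alpha\,v^\alpha=
\frac{\sum_{K_{Y/X}\cdot\alpha=0}Z(Y\mid\tau)_\alpha\,v^\alpha}
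     {\sum_{\alpha\in\Gamma_Y}Z(Y\mid1)_\alpha\,v^\alpha}.
\end{equation}
For a birational morphism $g$ of smooth projective $3$-folds, let
$g^!=PD\circ g^*\circ PD^{-1}$ on $H_2$.

\begin{theorem}\label{blowupthm}
Let $X$ be a projective $3$-fold with canonical singularities. Let $f\colon Y\to X$
and $f\circ g\colon Y'\to Y\to X$ be resolutions which are crepant outside $B$.
\begin{enumerate}
\item[(i)] $\Phi_Y(\tau)_\alpha=0$ for every admissible class $\alpha\notin N_Y$.
\item[(ii)] The identity
\[
\Phi_{Y'}(\tau)=\sum_\alpha\Phi_Y(\tau)_\alpha\,v^{g^!\alpha}
\]
holds in all admissible classes.
\end{enumerate}
If $K_X\cdot C\le0$ for all curves $C\subset B$, or if $K_X$ is nef, then both
statements hold in all classes.
\end{theorem}

Part (ii) compares any two resolutions which are crepant outside $B$. Over the
generic point of a curve not contained in $B$, both are the minimal resolution of a
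regular or Du Val surface germ. So they are dominated by a third such resolution
once finitely many points are added to $B$, and adding points affects none of the
definitions.

\begin{proof}
Let $d=\deg\tau$. By (\ref{dim}), the numerator of (\ref{Phi}) equals
$\sum_{\kappa(\alpha)=d}Z(Y\mid\tau)_\alpha v^\alpha$. As $\kappa$ vanishes on
$\Gamma_Y$, the series $\Phi_Y(\tau)$ only involves classes with $\kappa=d$. It is
zero if $d<0$. When $K_X$ is nef, every class with $\kappa\ge0$ is admissible. So
the last sentence of the theorem follows from (i) and (ii).

Subtracting an effective class preserves admissibility. Hence an identity of series
which holds in all admissible classes may be divided by the denominator of
(\ref{Phi}). We also need the following fact, which is immediate from the
definitions.

\smallskip
$(*)$ {\it Suppose that $\alpha_1+\xi$ is admissible, that $\alpha_1$ is effective,
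and that $\xi$ is the class of an effective cycle in $f^{-1}(B)$. Then
$\kappa(\xi)\ge0$, and if $\kappa(\xi)=0$ then $\xi\in\Gamma_Y$.}
\smallskip

In particular the admissible effective classes with $\kappa<d$, or those with
$\kappa\le d$, can serve as the set $\mathcal S$ of Section 2 for any smooth surface
in $f^{-1}(B)$.

Let $V_Y$ be the sum of $H^{\ge3}(Y)$ and the span of the classes $[D_i]$. A
$V_Y$-insertion has degree at least $0$. Its degree is $0$ only if each factor is
$\tilde\tau_0(\gamma)$ with $\gamma$ in the span of the $[D_i]$. Let $Z^\exc$ and
$R^\exc$ agree with $Z$ and $R$ in the classes of $\Gamma_Y$, and be zero in all
other classes. For a $V_Y$-insertion $\sigma$ and an admissible effective class
$\alpha$ with $\kappa(\alpha)\le d$, put
\[
\Theta(\sigma)_\alpha=Z(Y\mid\tau\sigma)_\alpha-
\sum_{\lambda\in N_Y}\Phi_Y(\tau)_\lambda\,Z^\exc(Y\mid\sigma)_{\alpha-\lambda}.
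\]
Call $Y$ {\it good} if $\Theta=0$ for every $\tau$. If $Y$ is good, then taking
$\sigma=1$ and dividing by the denominator of (\ref{Phi}) gives (i). The sum over
$\lambda$ vanishes unless $\kappa(\alpha)=d$, so a good $Y$ also satisfies
\begin{equation}\label{vanishing}
Z(Y\mid\tau\sigma)_\alpha=0\quad\text{for admissible $\alpha$ with }
\kappa(\alpha)<\deg\tau
\end{equation}
for all $\tau$ and all $V_Y$-insertions $\sigma$.

\medskip
\noindent{\bf Claim 1:} Suppose that $Y$ satisfies (\ref{vanishing}) and that $D$ is
a smooth member of $\{D_i\}$. Then $\Theta$ expands along $D$ with relative part
\begin{equation}\label{Psi}
\Psi(\sigma)_\alpha=R(Y/D\mid\tau\sigma)_\alpha-
\sum_{\lambda\in N_Y}\Phi_Y(\tau)_\lambda\,R^\exc(Y/D\mid\sigma)_{\alpha-\lambda}.
\end{equation}

The classes in $\tau$ restrict to zero on $D$. So by (\ref{degeneration}), the
family $Z(Y\mid\tau\sigma)$ expands along $D$ with relative part
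$R(Y/D\mid\tau\sigma)$. For $\tau=1$, Lemma \ref{leading}(i) and (\ref{vanishing})
give
\begin{equation}\label{relvanishing}
R(Y/D\mid\sigma)_{\alpha_1}=0\quad\text{for admissible $\alpha_1$ with }
\kappa(\alpha_1)<0 .
\end{equation}
Consider (\ref{degeneration}) for a $V_Y$-insertion and an admissible class
$\alpha'$ with $\kappa(\alpha')\le0$. By (\ref{relvanishing}) and $(*)$, each
nonzero term has $\iota_*\xi\in\Gamma_Y$. In such a term $\alpha_1\in\Gamma_Y$ if
and only if $\alpha'\in\Gamma_Y$. Therefore (\ref{degeneration}) remains true in the
class $\alpha'$ with $Z^\exc$ and $R^\exc$ in place of $Z$ and $R$. Apply this to
$\alpha'=\alpha-\lambda$, multiply by $\Phi_Y(\tau)_\lambda$, and sum over
$\lambda\in N_Y$. Since $D\cdot\lambda=0$, the shift by $\lambda$ changes neither
the Hilbert scheme nor the classes $C(\sigma_2,\omega)$. This proves Claim 1.

\medskip
\noindent{\bf Claim 2:} If all the $D_i$ are smooth, then $Y$ is good.

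We first prove (\ref{vanishing}). On the admissible classes with $\kappa<d$, the
family $Z(Y\mid\tau\sigma)$ expands along every $D_i$. Suppose that it has a leading
class $\alpha$, with $Z(Y\mid\tau\sigma)_\alpha\ne0$. Then $D_i\cdot\alpha\ge0$ for
all $i$ by Lemma \ref{leading}(ii), and (\ref{dim}) gives the contradiction
\[
d\le d+\deg\sigma=\kappa(\alpha)-\sum a_i\,D_i\cdot\alpha<d .
\]

By Claim 1, $\Theta$ now expands along every $D_i$. Suppose that it has a leading
class $\alpha$, with $\Theta(\sigma)_\alpha\ne0$. Then $\kappa(\alpha)=d$ by
(\ref{vanishing}), and again $D_i\cdot\alpha\ge0$ for all $i$. By (\ref{dim}), every
term of $\Theta(\sigma)_\alpha$ vanishes unless
$\deg\sigma=-\sum a_i\,D_i\cdot\alpha$. Hence $\alpha\in N_Y$ and $\deg\sigma=0$.
The divisor equation (\ref{divisor}) then forces $\sigma=1$.

Let $\Phi'$ be the part of $\Phi_Y(\tau)$ supported outside $N_Y$. In admissible
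classes, $\Theta(1)$ is the product of $\Phi'$ with the denominator of (\ref{Phi}),
whose constant term is $1$. Since $\Theta(1)$ vanishes in heights below that of
$\alpha$, we get $\Theta(1)_\alpha=\Phi'_\alpha=0$. This contradiction proves
Claim 2.

\medskip
\noindent{\bf Claim 3:} Let $p\colon\tilde Y\to Y$ be the blowup of a point or a
smooth connected curve $S\subset f^{-1}(B)$. If $\tilde Y$ is good, then $Y$ is good
and (ii) holds for $p$.

The components of $K_{\tilde Y/X}=p^*K_{Y/X}+K_{\tilde Y/Y}$ are the exceptional
divisor $F$ and the strict transforms of the $D_i$. The classes orthogonal to $F$
form the group $p^!H_2(Y,\Z)$. So $N_{\tilde Y}=p^!N_Y$ and
$p^*V_Y\subset V_{\tilde Y}$. By Claim 1 and Lemma \ref{leading}(i), the relative
part (\ref{Psi}) for $F\subset\tilde Y$ vanishes. That is,
\[
R(\tilde Y/F\mid\tau\,p^*\sigma)_{\alpha_1}=\sum_{\lambda\in N_Y}
\Phi_{\tilde Y}(\tau)_{p^!\lambda}\,
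R^\exc(\tilde Y/F\mid p^*\sigma)_{\alpha_1-p^!\lambda}
\]
for $V_Y$-insertions $\sigma$ and admissible $\alpha_1$ with $\kappa(\alpha_1)\le d$.

Substitute this into the formula (\ref{degeneration}) for $S\subset Y$, with
insertion $\tau\sigma$, $\omega=1$, and an admissible class $\alpha$ with
$\kappa(\alpha)\le d$. This is allowed by $(*)$. The coefficient of
$\Phi_{\tilde Y}(\tau)_{p^!\lambda}$ is the right side of (\ref{degeneration}) in
the class $\alpha-\lambda$, with $R^\exc$ in place of $R$. As in Claim 1, using
$(*)$ and (\ref{relvanishing}) for $F\subset\tilde Y$, it equals
$Z^\exc(Y\mid\sigma)_{\alpha-\lambda}$. Hence
\[
Z(Y\mid\tau\sigma)_\alpha=\sum_{\lambda\in N_Y}
\Phi_{\tilde Y}(\tau)_{p^!\lambda}\,Z^\exc(Y\mid\sigma)_{\alpha-\lambda}.
\]
The case $\sigma=1$ shows that
$\Phi_Y(\tau)=\sum_{\lambda\in N_Y}\Phi_{\tilde Y}(\tau)_{p^!\lambda}v^\lambda$ in
admissible classes. So $Y$ is good, and (ii) for $p$ follows from (i) for
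$\tilde Y$. This proves Claim 3.

\medskip
By embedded resolution, a sequence of blowups as in Claim 3 makes all the $D_i$
smooth. Claims 2 and 3 then show that every resolution which is crepant outside $B$
is good. This proves (i), and it proves (ii) for every blowup as in Claim 3.

In general, the exceptional locus of $g$ is the support of $K_{Y'/Y}$, which lies
over $B$. By the weak factorization theorem \cite[Theorem 0.1.1]{AKMW}, $Y'$ and $Y$
are joined by a chain of blowups and blowdowns with smooth connected centres over
$B$, and every member of the chain has a projective morphism to $Y$. The maps $p^!$
are injective and compatible with composition, so (ii) follows step by step.
\end{proof}

Suppose now that $X$ is terminal. Then the $D_i$ are all the exceptional divisors
of $f$. Call $f$ {\it divisorial} if some linear combination of them is $f$-ample.
This is automatic when $X$ is $\Q$-factorial \cite[Lemma 2.62]{K-M}. As $\Sing X$ is
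finite, $X$ always has a divisorial resolution which is the blowup of an ideal of
finite colength supported on $\Sing X$.

\begin{corollary}\label{terminal}
Let $X$ be a projective terminal $3$-fold, and assume that $K_X\cdot C<0$ for all
curves $C\subset B$. The series
\[
Z(X\mid\tau)=\sum_\beta Z(X\mid\tau)_\beta\,v^\beta
:=\sum_{\alpha\in N_Y}Z(Y\mid f^*\tau)_\alpha\,v^{f_*\alpha}
\]
is the same for all divisorial resolutions $f\colon Y\to X$ which are isomorphisms
over $X\setminus B$. If $X$ is smooth, then every resolution which is an isomorphism
over $X\setminus B$ satisfies
\begin{equation}\label{smooth}
Z(X\mid\tau)_\beta=Z(Y\mid f^*\tau)_{f^!\beta}\qquad
\text{for all }\beta\in H_2(X,\Z).
\end{equation}
\end{corollary}

\begin{proof}
Since $f$ is divisorial, only finitely many effective classes of $N_Y$ have a given
degree on an ample divisor of $X$, and the only one contracted by $f$ is $0$. Clear
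the denominator in (\ref{Phi}) and keep the terms indexed by the subgroup $N_Y$. By
Theorem \ref{blowupthm}(i) this gives
$\Phi_Y(\tau)=\sum_{\alpha\in N_Y}Z(Y\mid\tau)_\alpha v^\alpha$. Both statements now
follow from Theorem \ref{blowupthm}(ii).
\end{proof}

Taking $B=\Sing X$, we obtain invariants $Z(X\mid\tau)_\beta$ of any projective
terminal $3$-fold, for all descendents of classes of positive degree. By
(\ref{divisor}), formula (\ref{smooth}) also holds with arbitrary primary
insertions. The blowup formula of \cite{H-L} is the case where $f$ is the blowup of
one point.

The following example shows that Theorem \ref{blowupthm} fails in non-admissible
classes, and that it fails for non-canonical singularities.

\begin{example}\label{sharp}
Let $E$ be the Hirzebruch surface $\mathbb F_1$ and $C\subset E$ its $(-1)$-curve.
Let $Y=\PP(\cO\oplus\cO(2K_E))$. Identify $E$ with the section whose normal bundle
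is $\cO(2K_E)$. Let $E_\infty$ be the disjoint section and $\ell$ a fibre. Then
$K_Y\sim_\Q-\frac12E-\frac32E_\infty$. Contracting $E$ gives a cone $X$ with one
singular point, which is log terminal with discrepancy $-\frac12$. We have
$K_Y\cdot C=1$ and $N_{C/Y}=\cO(-1)\oplus\cO(-2)$, with $N_{C/E}=\cO(-1)$.

Put $\alpha=C+2\ell$, so that $E\cdot\alpha=0$ and $-K_Y\cdot\alpha=3$. Let $M$ be a
ruling of $E_\infty$, let $y\in Y$ be a general point, and put
$\tau=\tilde\tau_0([y])\,\tilde\tau_0([M])$. Both classes come from $X$.

An effective cycle of class $\alpha$ projects to the cycle $C$ on $E$. If it passes
through $y$, it contains the fibre $\ell_y$ through $y$. The remainder has degree
$-1$ on $E$, so it is $C+\ell'$ for a fibre $\ell'$. Suppose that the cycle also
meets $M$. Then its Euler characteristic is $3$, unless $\ell'$ is the unique fibre
$\ell_0$ which meets both $M$ and $C$, in which case it is $2$.

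Let $Q$ be the ruled surface over $C$. On the components $(C,\ell_0)$ of
$C\cup\ell_0$, the normal bundle in $Q$ has degrees $(-1,1)$, and $N_{Q/Y}$ has
degrees $(-1,0)$. So the only first order deformations of $C\cup\ell_0$ move
$\ell_0$ along $C$. Thus $I_2(Y,\alpha)$ is smooth of dimension $3$ at
$\ell_y\cup C\cup\ell_0$, and the two incidence conditions cut out this point
transversally. Hence
\[
Z(Y\mid\tau)_\alpha=q^2+O(q^3).
\]

Let $g\colon Y'\to Y$ be the blowup of $C$, with exceptional divisor $F$. Consider
an effective cycle of class $g^!\alpha$ which meets $y$ and $M$. It consists of
$\ell_y$, the strict transform $\tilde\ell'$ of a fibre, the section of $F\to C$
given by a line subbundle $L\subset N_{C/Y}$, and $m\ge0$ fibres of $F\to C$. We
have
\[
0=F\cdot g^!\alpha=F\cdot\tilde\ell'+\deg L-m,\qquad
F\cdot\tilde\ell'\le1,\qquad\deg L\le-1 .
\]
So $m=0$, $L=N_{C/E}$ and $\ell'=\ell_0$. Since $\ell_0$ is transversal to $E$, the
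cycle is a union of three disjoint smooth rational curves. Therefore every product
$Z(Y'\mid\tau)_{\lambda_0}\prod_{j\ge1}Z(Y'\mid1)_{\lambda_j}$ with
$\sum_{j\ge0}\lambda_j=g^!\alpha$ is $O(q^3)$.

Now form the quotients (\ref{Phi}) either over the smooth $3$-fold $Y$ with $B=C$,
or over $X$ with $B$ the vertex. In both cases the denominator for $Y$ is $1$,
because $K_Y$ is positive on all curves in $E$. In both cases
$\Phi_Y(\tau)_\alpha=q^2+O(q^3)$, while $\Phi_{Y'}(\tau)_{g^!\alpha}=O(q^3)$.
\end{example}

\section{\bf Flops of terminal $3$-folds and a flop formula}

By a {\it flop diagram} we mean a pair of small birational morphisms
\[
X\overset{\varphi}{\longrightarrow}W\overset{\varphi^+}{\longleftarrow}X^+
\]
of projective terminal $3$-folds, together with a $\varphi$-ample $\Q$-Cartier
$\Q$-divisor $H$ on $X$, such that its strict transform $H^+$ is $\Q$-Cartier and
$-H^+$ is $\varphi^+$-ample. The flops of the minimal model program are the diagrams
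in which $X$ and $X^+$ are $\Q$-factorial and $\varphi$ contracts an extremal ray
\cite[Chapter 6]{K-M}. For these, strict transform of divisors induces an
isomorphism $\phi_*\colon N_1(X)_\Q\to N_1(X^+)_\Q$. In this section we index the
invariants of Corollary \ref{terminal} by numerical classes.

We need to know that the contribution of contracted curves is local. This requires
proof, because the isolated points of a subscheme move over the whole $3$-fold. In
the next lemma $3$-folds may be disconnected. The partition function is then the
product of those of the components.

\begin{lemma}\label{local}
Let $h\colon Y\to W$ be a resolution of a normal projective $3$-fold which is an
isomorphism outside a finite set $\Sigma\subset W$, and let $E=h^{-1}(\Sigma)$. Let
$L_1,\dots,L_m$ be $\Q$-divisors on $Y$, some linear combination of which is
$h$-ample. For $e\in\Q^m$, let $Z(Y\mid1)_e$ be the sum of $Z(Y\mid1)_\alpha$ over
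the classes $\alpha$ contracted by $h$ with $(L_j\cdot\alpha)_j=e$. Then
$Z(Y\mid1)_e$ depends only on the analytic germ of $Y$ along $E$ and on the degrees
of the $L_j$ on the curves in $E$.
\end{lemma}

\begin{proof}
We may add the two-dimensional components of $E$ to the list of the $L_j$. Let $V^k$
be the part of weight $k$, which is the lowest weight, in
$H^k(Y,Y\setminus E)\cong H_{6-k}(E)$. By \cite[Proposition 8.2.5]{Deligne},
$V=\bigoplus V^k$ is spanned by the Gysin images of the cohomology of resolutions of
the components of $E$. It contains the Gysin images from all smooth subvarieties of
$E$, and it is preserved by pullback under blowups with centres in $E$. The space
$V$, these maps, and the restrictions to subvarieties of $E$ all depend only on the
germ. We use elements of $V$ in insertions through the map $V\to H^*(Y)$.

Let $Y^*$ be a second $3$-fold with the same local data. We show that
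\[
\Theta(\sigma)_e=Z(Y\mid\sigma)_e-Z(Y^*\mid\sigma)_e
\]
vanishes for all $V$-insertions $\sigma$. For a smooth $S\subset E$, the classes
$C(\sigma,\omega)_{\xi,k}$ are the same for $Y$ and $Y^*$. So $\Theta$ satisfies
(\ref{expand}) for every smooth surface $D\subset E$, with curve classes replaced by
their degree vectors $e$. The relative part $\Psi$ is the difference of the relative
classes of $Y$ and $Y^*$. Lemma \ref{leading} holds in this setting with the same
proof, the height being given by any $h$-ample combination of the $L_j$.

Suppose first that $E$ is a divisor with smooth components $D_i$, and that
$-\sum b_iD_i$ is $h$-ample for some $b_i\ge0$. A leading class of $\Theta$ is
nonnegative on all the $D_i$, so it is $e=0$. Choose $\sigma$ with
$\Theta(\sigma)_0\ne0$ and with as few factors as possible. Then $\sigma\ne1$, since
the partition functions are reduced. By linearity we may assume that
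$\sigma=\sigma'\cdot\iota_*\omega$, where $\omega$ is a single descendent of a class
on some $D_i$. Expand along this $D_i$. With empty $\omega$, formula (\ref{expand})
says that $\Theta(\sigma_1)_0$ is $\Psi(\sigma_1)_0$ plus terms involving shorter
insertions. By induction, $\Psi(\sigma_1)_0=0$ whenever $\sigma_1$ is shorter than
$\sigma$. Now (\ref{expand}) gives $\Theta(\sigma'\cdot\iota_*\omega)_0=0$, a
contradiction. So $\Theta=0$ in this case.

In general, take a resolution $Y_1\to W$ by blowups with centres over $\Sigma$,
starting with the blowup of $\Sigma$. A sequence of blowups of $Y$ with smooth
centres over $\Sigma$ gives a $3$-fold which dominates $Y_1$ and on which the
preimage of $\Sigma$ is a simple normal crossing divisor. By
\cite[Lemma 2.62]{K-M}, applied over $Y_1$, this $3$-fold falls under the case just
treated. Perform the same blowups on $Y^*$, and add each exceptional divisor to the
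$L_j$.

It remains to descend along one blowup $\tilde Y\to Y$, with exceptional divisor
$F$. If $\Theta=0$ for $\tilde Y$, then the relative classes of $\tilde Y/F$ and
$\tilde Y^*/F$ agree by Lemma \ref{leading}(i). Formula (\ref{degeneration}) then
gives $\Theta=0$ for $Y$.
\end{proof}

\begin{theorem}\label{flopthm}
Let $X\to W\leftarrow X^+$ be the flop of an extremal ray of a $\Q$-factorial
terminal projective $3$-fold.
\begin{enumerate}
\item[(i)] If $\varphi_*\beta=0$, then
\[
Z(X\mid1)_\beta=Z(X^+\mid1)_{-\phi_*\beta}.
\]
\item[(ii)] Let $\tau$ be a product of descendents of classes in $H^{>0}(W)$. There
is a series $\Phi(\tau)$, with finitely many terms over each class in $N_1(W)_\Q$,
such that
\begin{align*}
Z(X\mid\varphi^*\tau)&=\Phi(\tau)\cdot
\sum_{\varphi_*\beta=0}Z(X\mid1)_\beta\,v^\beta,\\
Z(X^+\mid\varphi^{+*}\tau)&=\phi_*\Phi(\tau)\cdot
\sum_{\varphi^+_*\beta=0}Z(X^+\mid1)_\beta\,v^\beta .
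\end{align*}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f\colon Y\to X$ and $f^+\colon Y^+\to X^+$ be resolutions obtained by blowing
up ideals of finite colength supported on the singular loci.

We begin with (ii). The maps $Y\to W$ and $Y^+\to W$ are isomorphisms outside the
finite set $B=\Sing W$. Apply Theorem \ref{blowupthm} to $W$, and let $\Phi_Y(\tau)$
denote the series (\ref{Phi}) formed over $W$. Since $K_{Y/W}=K_{Y/X}$, the group
$N_Y$ is the same over $W$ as over $X$. Clearing the denominator in (\ref{Phi}) and
keeping the terms in $N_Y$ gives
\[
\sum_{\alpha\in N_Y}Z(Y\mid\tau)_\alpha\,v^\alpha=\Phi_Y(\tau)\cdot
\sum_{\alpha\in N_Y,\ \varphi_*f_*\alpha=0}Z(Y\mid1)_\alpha\,v^\alpha .
\]
Pushing forward to $X$ yields the first formula with $\Phi(\tau)=f_*\Phi_Y(\tau)$.
In the same way we obtain the second formula with $f^+_*\Phi_{Y^+}(\tau)$ as the
first factor.

Choose a divisorial resolution $\hat Y\to W$ which is an isomorphism outside $B$ and
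dominates $Y$ and $Y^+$. By Theorem \ref{blowupthm}, $\Phi_Y(\tau)$ and
$\Phi_{Y^+}(\tau)$ are pushforwards of $\Phi_{\hat Y}(\tau)$, which is supported on
effective classes in $N_{\hat Y}$. There are finitely many of these over each class
of $W$. The pullbacks to $\hat Y$ of a divisor on $X$ and of its strict transform on
$X^+$ differ by exceptional divisors. So $\phi_*$ takes the image in $X$ of a class
of $N_{\hat Y}$ to its image in $X^+$. Hence
$f^+_*\Phi_{Y^+}(\tau)=\phi_*\Phi(\tau)$, and (ii) is proved.

For (i), consider an arbitrary flop diagram and put
\[
G(X,H)=\sum_{\varphi_*\beta=0}Z(X\mid1)_\beta\,u^{H\cdot\beta}.
\]
A class on an extremal ray is determined by its degree on $H$. So it suffices to
prove, for all flop diagrams, that
\begin{equation}\label{symmetry}
G(X,H)=G(X^+,-H^+).
\end{equation}

The series $G$ has constant term $1$ and is multiplicative on disjoint unions. Apply
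Lemma \ref{local} to $Y\to W$, taking for the $L_j$ the divisor $f^*H$ and the
exceptional divisors. Ideals of finite colength can be carried across analytic
isomorphisms. It follows that $G(X,H)$ depends only on the analytic germ of $X$
along $\varphi^{-1}(\Sing W)$ and on the degrees of $H$ on the contracted curves.

Call $w\in\Sing W$ {\it symmetric} if the germs of $X$ and $X^+$ along the fibres
over $w$ are isomorphic, by a map which matches the degrees of $H$ and $-H^+$. Then
(\ref{symmetry}) holds whenever all singular points are symmetric. Put
$H_W=\varphi_*H$. Over the analytic germ $(W,w)$ we have
\[
X={\rm Proj}\bigoplus_n\cO_W(nH_W),\qquad
X^+={\rm Proj}\bigoplus_n\cO_W(-nH_W),
\]
with $n\ge0$ sufficiently divisible. So the diagram over $w$ depends only on the
class of $H_W$ in the local class group tensored with $\Q$. If this class is zero,
$w$ is symmetric.

By Mori's classification \cite{Mori}, \cite[\S6]{Reid}, a terminal germ is a cyclic
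quotient singularity, which is $\Q$-factorial, or has one of the following forms.
\begin{enumerate}
\item[(a)] $\{x^2=g(y,z,t)\}/\Z_r$ with $r\ge1$, where $\Z_r$ acts diagonally.
\item[(b)] $\{xy=g(z^r,t)\}/\Z_r$ with $r\ge2$, where $g(z^r,t)$ is reduced and
$\Z_r$ has weights $(a,-a,1,0)$ with $\gcd(a,r)=1$.
\end{enumerate}
Points of index one are of type (a). Conversely, all germs as in (b) are terminal,
also for $r=1$.

Points of type (a) are symmetric, by the argument of \cite{Kollar1}. The involution
$j\colon x\mapsto-x$ descends to $(W,w)$, with $\Q$-factorial quotient $\C^3/\Z_r$.
Hence $H_W+j^*H_W$ is $\Q$-Cartier, and $j$ lifts to the required isomorphism.

\medskip
\noindent{\bf Claim:} Let $w$ be a point which is not symmetric. There is a flop
diagram $X_0\to W_0\leftarrow X_0^+$ which satisfies (\ref{symmetry}), which agrees
over one singular point with the given diagram over $w$, and whose other singular
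points are symmetric.

The point $w$ is of type (b). The class group of $\{xy=g(z^r,t)\}$ is generated by
the divisors $\{x=b=0\}$, where $b$ runs over the irreducible factors of $g(z^r,t)$,
and their sum is zero \cite[2.2.7]{Kollar2}. Write the pullback of $H_W$ as a
$\Z_r$-invariant rational combination of these divisors, and group the factors by
their coefficients. Since $g(z^r,t)$ is reduced and $r\ge2$, it is not divisible by
$z$. So each group has an invariant equation. With $\zeta=z^r$ we get
$g=g_1\cdots g_m$ in $\C\{\zeta,t\}$, and the pullback of $H_W$ has class
\[
\sum c_i\,\{x=g_i=0\},\qquad c_1<\dots<c_m .
\]

For each $i$ choose a curve of large bidegree in $\PP^1_\zeta\times\PP^1_t$, general
among those whose equation agrees with $g_i$ to high order at the origin. The sum of
these curves is reduced and contains neither of the lines $\zeta=0,\infty$. No two
of the curves meet on these lines except at the origin. The reduced plane curve germ
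$\zeta g=0$ is finitely determined. So a coordinate change, tangent to the identity
to high order, preserves $\zeta$ and takes each $g_i$ to the new equation, up to
units. It lifts equivariantly to $(z,t)$, and a unit in $g$ can be absorbed in $y$.
We may therefore assume that the $g_i$ are the equations of the chosen curves. Let
$\Delta_i$ be their preimages in $T=\PP^1_z\times\PP^1_t$.

Let $\overline W$ be the blowup of $T\times\PP^1_x$ along
$(\sum\Delta_i)\times0$. Its singular points lie in charts $\{xy=g\}$. Let
$\overline X$ be obtained from $T\times\PP^1_x$ by blowing up $\Delta_1\times0$,
then the copy of $\Delta_2$ in the strict transform of $T\times0$, and so on. Let
$F_i=\{x=g_i=0\}$ on $\overline W$. Its strict transform on $\overline X$, also
written $F_i$, is the Cartier divisor produced by the $i$-th blowup. The singular
points of $\overline X$ lie in the loci $u_i=v_i=0$ of charts
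\begin{equation}\label{charts}
\{u_iv_i=g_i\},\qquad i=1,\dots,m,
\end{equation}
and $\overline X\to\overline W$ is given there by $x=u_ig_1\cdots g_{i-1}$ and
$y=v_ig_{i+1}\cdots g_m$.

Consider a point of $T$ which lies on exactly $\Delta_{i_1},\dots,\Delta_{i_k}$,
with $i_1<\dots<i_k$. The fibre of $\overline X$ over it is a chain of $k+1$
rational curves, and $\overline X\to\overline W$ contracts all but the two ends. The
degrees of $\sum c_iF_i$ on the contracted curves are $c_{i_{j+1}}-c_{i_j}>0$. So
$\overline X\to\overline W$ is small, and $\sum c_iF_i$ is relatively ample. Blowing
up in the reverse order gives $\overline X^+\to\overline W$, on which $-\sum c_iF_i$
is relatively ample.

Let $\Z_r$ act on $(z,t,x)$ with weights $(1,0,a)$. The action on $\overline W$ is
free except at the points $x=y=0$ over $z=0,\infty$, and along the four curves
$z=0,\infty$ in the sections $x=\infty$ and $y=\infty$. Near these two sections
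$\overline W$ is smooth and agrees with $\overline X$ and $\overline X^+$. Divide
all three varieties by $\Z_r$, and resolve minimally the four curves of transversal
quotient singularities. The remaining singular points of the base are of the form
(b), possibly with $r=1$, so they are terminal. We obtain a flop diagram
$X_0\to W_0\leftarrow X_0^+$, with $H_0$ descended from $\sum c_iF_i$.

Over the origin this diagram agrees with the given one over $w$. At the other points
of index $r$ only one $\Delta_i$ is present, so both small maps are isomorphisms
there. Hence all singular points other than the origin are symmetric.

Now translate $\Delta_i$ by $t\mapsto t+s_i$, and repeat the construction over a
neighbourhood of $s=0$ in $\C^m$. This gives a family of flop diagrams
$X_s\to W_s\leftarrow X_s^+$ with divisors $H_s$. Each chart (\ref{charts}) involves
only one of the curves, so translating back identifies it with the chart at $s=0$.
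Thus the singular points of the $X_s$ form disjoint sections, along which the family
is trivial. Blowing up a constant ideal along each section gives a smooth projective
family of resolutions $Y_s\to X_s$.

The classes on $Y_s$ which enter a coefficient of $G(X_s,H_s)$ are specified by
their degrees on divisors defined on the whole family: the exceptional divisors,
$H_s$, and an ample divisor of $W_s$. By deformation invariance, $G(X_s,H_s)$ does
not depend on $s$. The same holds for $G(X_s^+,-H_s^+)$. For general $s$, no two of
the translated curves meet on $z=0$ or $z=\infty$. Then all singular points of $W_s$
are symmetric, so (\ref{symmetry}) holds. Hence it holds for $s=0$, which proves the
Claim.

\medskip
Let $X_j\to W_j\leftarrow X_j^+$, $j=1,\dots,n$, with divisors $H_j$, be the
diagrams given by the Claim for the non-symmetric points of $W$. The disjoint unions
\[
X\sqcup X_1^+\sqcup\dots\sqcup X_n^+\qquad\text{and}\qquad
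X^+\sqcup X_1\sqcup\dots\sqcup X_n
\]
have isomorphic germs over the singular points of their bases, with matching
degrees. Therefore
\[
G(X,H)\prod_jG(X_j^+,-H_j^+)=G(X^+,-H^+)\prod_jG(X_j,H_j).
\]
The two products are equal and invertible. Cancelling them gives (\ref{symmetry}).
\end{proof}

For a $\Q$-factorial terminal projective $3$-fold $X$, write
$\log Z(X\mid1)=\sum_\beta F_\beta v^\beta$, with $F_\beta=0$ for non-effective
$\beta$. Put $\widetilde F_X(\beta)=F_\beta+F_{-\beta}$.

\begin{corollary}
Let $\phi\colon X\dashrightarrow X'$ be a birational map between $\Q$-factorial
terminal projective $3$-folds with nef canonical divisors. Then
$\widetilde F_{X'}(\phi_*\beta)=\widetilde F_X(\beta)$ for all
$\beta\in N_1(X)_\Q$. Thus $\widetilde F$, computed on any minimal model, is a
birational invariant of non-uniruled $3$-folds.
\end{corollary}

\begin{proof}
The map $\phi$ is a composition of flops \cite{Kollar1, Kawamata}, so we may assume
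that it is a single flop. Take logarithms in Theorem \ref{flopthm}(ii) with
$\tau=1$. The terms coming from $\log\Phi(1)$ correspond under $\phi_*$. By Theorem
\ref{flopthm}(i), the remaining terms correspond under $-\phi_*$.
\end{proof}

When $X$ is smooth and the flopped curves are disjoint $(-1,-1)$-curves, Theorem
\ref{flopthm} gives the symmetry and the factorization found in \cite{H-L}. In that
case Hu and Li also evaluate the exceptional factor and study its analytic
continuation. We have not obtained a closed formula for this factor for a general
terminal flop. Nor have we shown that the invariants of Corollary \ref{terminal} are
constant in families in which the singularities change. The logarithmic degeneration
formula of Maulik and Ranganathan \cite{M-R} seems the natural tool for that
question.

\begin{thebibliography}{MNOP2}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk,
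{\it Torification and factorization of birational maps}, J. Amer. Math. Soc.
{\bf 15} (2002), 531--572.

\bibitem[B-L]{B-L} L. Borisov, A. Libgober, {\it Elliptic genera of singular
varieties}, Duke Math. J. {\bf 116} (2003), 319--351.

\bibitem[Ca]{Calabrese} J. Calabrese, {\it Donaldson-Thomas invariants and flops},
J. Reine Angew. Math. {\bf 716} (2016), 103--145.

\bibitem[De]{Deligne} P. Deligne, {\it Th\'eorie de Hodge, III}, Publ. Math. IH\'ES
{\bf 44} (1974), 5--77.

\bibitem[H-S]{H-S} Y. He, A. Sheshmani, {\it Toric Landau-Ginzburg models in
threefold divisorial contractions}, arXiv:2605.20126.

\bibitem[HLR]{HLR} J. Hu, T.-J. Li, Y. Ruan, {\it Birational cobordism invariance of
uniruled symplectic manifolds}, Invent. Math. {\bf 172} (2008), 231--275.

\bibitem[H-L]{H-L} J. Hu, W.-P. Li, {\it The Donaldson-Thomas invariants under
blowups and flops}, arXiv:math/0505542.

\bibitem[Ji]{Jiang} Y. Jiang, {\it Donaldson-Thomas invariants of Calabi-Yau
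orbifolds under flops}, arXiv:1512.00508.

\bibitem[Ka]{Kawamata} Y. Kawamata, {\it Flops connect minimal models}, Publ. Res.
Inst. Math. Sci. {\bf 44} (2008), 419--423.

\bibitem[Ke1]{Ke1} H.-Z. Ke, {\it Stable pair invariants under blow-ups},
arXiv:1407.6138.

\bibitem[Ke2]{Ke2} H.-Z. Ke, {\it A flop formula for Donaldson-Thomas invariants},
arXiv:1601.02758.

\bibitem[Ko1]{Kollar1} J. Koll\'ar, {\it Flops}, Nagoya Math. J. {\bf 113} (1989),
15--36.

\bibitem[Ko2]{Kollar2} J. Koll\'ar, {\it Flips, flops, minimal models, etc.},
Surveys in Differential Geometry {\bf 1} (1991), 113--199.

\bibitem[K-M]{K-M} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.

\bibitem[L-R]{L-R} A.-M. Li, Y. Ruan, {\it Symplectic surgery and Gromov-Witten
invariants of Calabi-Yau 3-folds}, Invent. Math. {\bf 145} (2001), 151--218.

\bibitem[L-W]{L-W} J. Li, B. Wu, {\it Good degeneration of Quot-schemes and coherent
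systems}, Comm. Anal. Geom. {\bf 23} (2015), 841--921; arXiv:1110.0390.

\bibitem[LQW]{LQW} W.-P. Li, Z. Qin, W. Wang, {\it Vertex algebras and the
cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann.
{\bf 324} (2002), 105--133.

\bibitem[MNOP1]{MNOP1} D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande,
{\it Gromov-Witten theory and Donaldson-Thomas theory, I}, Compos. Math. {\bf 142}
(2006), 1263--1285.

\bibitem[MNOP2]{MNOP2} D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande,
{\it Gromov-Witten theory and Donaldson-Thomas theory, II}, Compos. Math. {\bf 142}
(2006), 1286--1304.

\bibitem[M-P]{M-P} D. Maulik, R. Pandharipande, {\it A topological view of
Gromov-Witten theory}, Topology {\bf 45} (2006), 887--918.

\bibitem[M-R]{M-R} D. Maulik, D. Ranganathan, {\it Logarithmic enumerative geometry
for curves and sheaves}, arXiv:2311.14150.

\bibitem[Mc]{McLean} M. McLean, {\it Reeb orbits and the minimal discrepancy of an
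isolated singularity}, Invent. Math. {\bf 204} (2016), 505--594.

\bibitem[Mo]{Mori} S. Mori, {\it On 3-dimensional terminal singularities}, Nagoya
Math. J. {\bf 98} (1985), 43--66.

\bibitem[P-P]{P-P} R. Pandharipande, A. Pixton, {\it Descendents on local curves:
rationality}, Compos. Math. {\bf 149} (2013), 81--124.

\bibitem[Re]{Reid} M. Reid, {\it Young person's guide to canonical singularities},
Proc. Sympos. Pure Math. {\bf 46}, Part 1 (1987), 345--414.

\bibitem[Th]{Thomas} R. P. Thomas, {\it A holomorphic Casson invariant for
Calabi-Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. {\bf 54}
(2000), 367--438.

\bibitem[To]{Toda} Y. Toda, {\it Curve counting theories via stable objects II:
DT/ncDT flop formula}, J. Reine Angew. Math. {\bf 675} (2013), 1--51.

\end{thebibliography}

\end{document}
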